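\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\hF}{\widehat F}
\newcommand{\hG}{\widehat G}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title[Finite Type Invariants of Closed Braids]{Finite Type Invariants and Concordance\\ of Closed Braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed braid and its axis form a link in the $3$-sphere. It is shown that the
$\Z/p$-valued finite type invariants of this link determine the braid up to
conjugacy, provided that the order of its permutation is a power of the prime
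$p$. It is also shown that any two closed braids which are concordant in the
solid torus are isotopic. Both results come from a conjugacy theorem for the
action of braids on a free pro-$p$ group.
\end{abstract}
\maketitle

\section*{Introduction}

Finite type invariants separate pure braids \cite{BN2,Kohno}. In the treatment
of Mostovoy and Willerton \cite{MW} this comes down to the injectivity of the
Magnus expansion of a free group. Whether they separate knots and links is the
main open problem of the subject. A link can be regarded as an equivalence class
of braids, and distinct classes might merge in every nilpotent quotient even
though distinct braids do not. This difficulty is raised at the end of \cite{MW}
and made precise in \cite{MS}.

Here the problem is solved for a class of links which contains every link with
one unknotted component added. Let $L(\beta)\subset S^3$ consist of the closure
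of a braid $\beta$ and its axis. We prove that if the permutation of $\beta$ has
order a power of a prime $p$, then the $\Z/p$-valued finite type invariants of
$L(\beta)$ determine the conjugacy class of $\beta$. These are invariants of
arbitrary links: crossing changes need respect neither the braiding nor the
axis. Every knot is the closure of a braid on $p^k$ strands for large $k$. So
two distinct oriented knots, for instance a non-invertible knot and its inverse,
are distinguished as soon as each is given an axis of this kind, however the
axes are chosen. We also prove that closed braids which are concordant in the
solid torus are isotopic, with no condition on the permutation.

Both statements follow from one about free groups. Braids are the automorphisms
of a free group which permute the conjugacy classes of the generators and fix
their product. The same conditions define an uncountable group of automorphisms
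of the free pro-$p$ group. It contains the images of string links \cite{HL} and
of Galois groups \cite{Ihara}. Our main theorem is that braids which are
conjugate in this large group are conjugate in the braid group.

The closest earlier results use \emph{all} finite quotients. Liu \cite{Liu}
showed that these determine a mapping class up to finitely many conjugacy
classes, and Xu \cite{Xu} has recently established profinite rigidity among
lattices in ${\rm PSL}_2({\bf C})$. The separability theorems for $3$-manifold
groups on which such work depends are not available when only $p$-groups are
allowed. As in \cite{Liu}, we match periodic orbits by means of Lefschetz
numbers. We then show that the matching preserves enough of the linking numbers
between orbits, and that these linking numbers determine a pseudo-Anosov map.
The plan is analogous to the reconstruction of curves over finite fields by
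Tamagawa \cite{Tamagawa} and Mochizuki \cite{Mochizuki}. Its last step may be
compared with the recovery of flows from the free homotopy classes of their
orbits \cite{BFM}.

Section~1 states the theorems and reduces the topological ones to the algebraic
one. Section~2 computes some linking numbers of periodic points, and Section~3
recovers a map from them. Section~4 shows that $p$-groups tell periodic orbits
apart. In Section~5 Fox calculus is used to find linking numbers inside the
pro-$p$ completion, which settles the pseudo-Anosov case. Reducible braids are
treated in Section~6, and the last section says what remains open.

Throughout, $p$ is a fixed prime and a hat denotes pro-$p$ completion. The free
group on $x_1,\dots,x_n$ is $F$, and $\partial=x_n\cdots x_1$. Braids are
identified with automorphisms of $F$ fixing $\partial$. Links are oriented and
ordered, and the axis is the last component of $L(\beta)$.

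\section{Finite type invariants and free pro-$p$ groups.}

This section contains the three main statements and the deduction of the last
two from the first.

Call an automorphism $\varphi$ of $\hF$ an \emph{Artin automorphism} if it fixes
$\partial$ and permutes the conjugacy classes of the $x_i$. It is \emph{pure} if
the permutation is trivial.

\begin{theorem}\label{main}
Let $\beta$ and $\beta'$ be braids. If $\varphi\beta\varphi^{-1}=\beta'$ for some
Artin automorphism $\varphi$ of $\hF$, then $\beta$ and $\beta'$ are conjugate in
the braid group.
\end{theorem}

This is proved in Sections~2--6.

\begin{theorem}\label{links}
Suppose that the order of the permutation of $\beta$ is a power of $p$. If all
$\Z/p$-valued finite type invariants of links in $S^3$ agree on $L(\beta)$ and
$L(\beta')$, then $\beta$ and $\beta'$ are conjugate.
\end{theorem}

\begin{proof}
For a group $\pi$ let $D_r\pi$ consist of the elements congruent to $1$ modulo
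the $r$th power of the augmentation ideal of $(\Z/p)\pi$. If $\pi$ is finitely
generated, the groups $\pi/D_r\pi$ are finite $p$-groups with inverse limit
$\widehat\pi$. To a link with group $\pi$ associate $\pi/D_r\pi$, together with
the conjugacy class of the pair (meridian, longitude) of each component. We claim
that the characteristic function of each isomorphism type of such data is a
$\Z/p$-valued finite type invariant.

Let the link be the closure of a string link. By Milnor's presentation
\cite{Milnor}, the data are determined by the terms of degree less than $r$ in
the mod $p$ Magnus expansions of the longitudes of the string link. These
finitely many coefficients are finite type invariants of string links
\cite{BN1,Lin}. Any $\Z/p$-valued function of them is a polynomial, and so is of
some finite type $d$. A singular link with $d+1$ double points is the closure of
a singular string link with $d+1$ double points. The claim follows.

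So the data for $L(\beta)$ and $L(\beta')$ are isomorphic for all $r$. By
compactness there is an isomorphism $\widehat\pi\to\widehat\pi'$ which respects
each pair (meridian, longitude) up to conjugacy. In particular the linking
numbers with the axis agree, so the two permutations have the same cycle lengths.

Now $\pi=F\rtimes\cl\tau$, where $\tau$ acts by $\beta$ and $(\tau,\partial)$ is
the pair belonging to the axis. Since $\beta$ acts on $H_1(F)$ with $p$-power
order, $\widehat\pi=\hF\rtimes\Z_p$. The same holds for $\pi'$. Adjust the
isomorphism by a conjugation so that it takes $(\tau,\partial)$ to
$(\tau',\partial)$. It preserves $\hF$, which is the closed normal subgroup
generated by the other meridians. Its restriction to $\hF$ is an Artin
automorphism conjugating $\beta$ to $\beta'$, and Theorem~\ref{main} applies.
\end{proof}

Two links in the solid torus $V$ are \emph{concordant} if they cobound disjoint
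locally flat annuli in $V\times[0,1]$. We shall use the theorem of
Gonz\'alez-Meneses \cite{GM} that braids whose $N$th powers are conjugate, for
some $N>0$, are themselves conjugate.

\begin{theorem}\label{concordance}
Closed braids which are concordant in the solid torus are closures of conjugate
braids.
\end{theorem}

\begin{proof}
The braids $\beta$ and $\beta'$ have the same number $n$ of strands. Put $N=n!$
and lift the concordance to the $N$-fold cover of $V\times[0,1]$. Its exterior
is a homology cobordism between the exteriors of the closures of the pure braids
$\beta^N$ and $\beta'^N$. By Stallings' theorem \cite{Stallings} both ends induce
isomorphisms on all nilpotent quotients of the fundamental groups, and hence on
their pro-$p$ completions. The resulting isomorphism between the ends is the
identity on the boundary torus and takes meridians to conjugates of meridians. As
above, $\beta^N$ and $\beta'^N$ are conjugate. So $\beta$ and $\beta'$ are too.
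\end{proof}

\section{Periodic points and their linking numbers.}

In this section linking numbers are computed for orbits which spend almost all
their time near a fixed point. Such orbits will serve as probes for all others.

\subsection{Linking numbers and pseudo-Anosov maps}

Let $S$ be the sphere with marked points $P=\{1,\dots,n,\infty\}$, and let
$\Gamma(P)$ be its pure mapping class group. This is the pure braid group modulo
its centre. It is residually torsion-free nilpotent \cite{FR}, so roots in it are
unique.

For a $1$-cycle $C$ in $S$ missing the points $c$ and $d$, let $w(C;c,d)$ be the
multiplicity at $c$ minus the multiplicity at $d$ of a $2$-chain bounded by $C$.
Let $\Phi$ be an orientation-preserving homeomorphism of $S$ fixing $a,b,c,d$,
where $\{a,b\}\cap\{c,d\}=\emptyset$. Choose a path $\alpha$ from $a$ to $b$
missing $c$ and $d$, and define the \emph{linking number}
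\[ [a,b;c,d]=w(\Phi\alpha-\alpha;c,d). \]
It does not depend on $\alpha$ and is additive in each pair. Up to a universal
sign it is the winding number of the cross-ratio $(a-c)(b-d)/(a-d)(b-c)$ along an
isotopy from the identity to $\Phi$; to see this, normalise the isotopy so that
$c=0$ and $d=\infty$. Hence $[a,b;c,d]=[c,d;a,b]$. For points of $\Fix(f^m)$ it
is understood that $\Phi=f^m$.

Now let $f$ be a pseudo-Anosov map representing a pure braid $\beta$; see
\cite{FLP,FM} for the basic theory. Give $S$ the associated singular flat metric
of area one. Its one-pronged singularities are marked. Blow up the marked points
to circles and form the mapping torus. Its fundamental group is
$G=F\rtimes\cl\tau$, and the \emph{degree} is the homomorphism $G\to\Z$ with
kernel $F$ and $\tau\mapsto1$. An element of $G$ is \emph{peripheral} if it is
conjugate into a boundary torus. It is \emph{periodic} if it is represented by a
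closed orbit of the suspension flow, possibly multiple or on the boundary,
oriented so as to have positive degree. A point $c\in\Fix(f^m)-P$ gives a
periodic element $\cl c$ of degree $m$, defined up to conjugation by $F$. Two
such points $c,d$ are \emph{homologous} if $\cl c$ and $\cl d$ agree in $H_1(G)$,
that is, if $[c,d;i,j]=0$ for all $i,j\in P$.

Four standard facts will be used.
\begin{itemize}
\item[(F1)] The points of $\Fix(f^m)-P$ have non-zero index and lie in distinct
Nielsen classes. The fixed points on a boundary circle, if there are any, form a
class of negative index \cite{JG}.
\item[(F2)] Let $c$ be uniformly distributed in $\Fix(f^m)$. If $m$ and the
distances between $t_1,\dots,t_r\in\Z/m$ tend to infinity, then the law of
$(f^{t_1}c,\dots,f^{t_r}c)$ tends to the product of the area measures.
\item[(F3)] Let $F_0$ be normal in $G$ and of finite index in $F$. As
$m\to\infty$, the $F/F_0$-conjugates of the elements $\cl c$, for
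$c\in\Fix(f^m)-P$, become equidistributed among the elements of degree $m$ of
$G/F_0$. In particular, the largest proportion of $\Fix(f^m)$ lying in one
homology class tends to zero.
\item[(F4)] Let $K$ have finite index in $G$. The classes of the periodic
elements of $K$ contain a semigroup which generates the group $H_1(K)$. The
convex cone which they span in $H_1(K;\R)$ is spanned by finitely many of them
\cite{Fried}.
\end{itemize}
The last three come from a Markov partition \cite{Fried,PP}. Closed paths in its
transition graph correspond to closed orbits, bijectively apart from finitely
many primitive orbits. The Perron--Frobenius theorem gives (F2). It gives (F3)
when applied to the lift of $f$ to the branched cover defined by $F_0$, which is
again mixing. In (F4) one takes the loops at a vertex of the lifted graph for the
semigroup, and the simple cycles for the cone.

\subsection{Excursions}

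We shall let $m$ tend to infinity along a non-principal ultrafilter. Limits,
bounds and the word ``eventually'' refer to this ultrafilter, and the index $m$
is usually omitted. A \emph{time} is a sequence of elements $t\in\Z/m$. Two times
are \emph{near} if the distance between them is bounded, and \emph{far}
otherwise.

Let $o$ be a fixed point of $f$ which is either unmarked and non-singular, or
one-pronged. Let $W(o)$ be the union of its stable and unstable leaves. This set
has area zero and contains no other periodic point. A given point lies in $W(o)$
for at most two choices of $o$. A point $x\ne o$ on both leaves is
\emph{homoclinic}. It defines a loop $C_x$, which runs from $o$ to $x$ along the
unstable leaf and returns along the stable leaf.

Fix a small round neighbourhood $U$ of $o$. A sequence of points $y\in\Fix(f^m)$
\emph{stays at $o$, with excursions $x_1,\dots,x_r$ at times $t_1,\dots,t_r$}, if
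the following hold. The times are pairwise far; $f^{t_j}y$ tends to the
homoclinic point $x_j$; and for some constant $N$ one has $f^ty\in U$ whenever
$t$ is at distance at least $N$ from all the $t_j$.

\begin{lemma}\label{excursion}
{\rm(a)} Such a sequence exists for any homoclinic points $x_j$ and any pairwise
far times $t_j$.

{\rm(b)} For any such sequence and any $\delta>0$, eventually
\[ [o,y;c,d]=\sum_j w(C_{x_j};f^{t_j}c,f^{t_j}d) \]
for all $c,d\in\Fix(f^m)$ such that, for each $j$, the points $f^{t_j}c$ and
$f^{t_j}d$ are at distance at least $\delta$ from $C_{x_j}$.

{\rm(c)} If $r=1$ then $[o,y;c,d]$ is bounded, uniformly in
$c,d\in\Fix(f^m)-\{o,y\}$.
\end{lemma}

\begin{proof}
Part (a) is the shadowing lemma for the hyperbolic set formed by $o$ and the
orbits of the $x_j$. If $o$ is one-pronged, apply it in a double cover branched
at $o$ and at another marked point.

For (b), lift the times to integers $t_1<\dots<t_r<t_1+m$, and put $t_0=t_r-m$
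and $t_{r+1}=t_1+m$. For $x\in U$ write $\overline{ox}$ for the radial segment.
The path $\alpha_j=f^{-t}(\overline{o\,f^ty})$ from $o$ to $y$ is the same for
all $t\in[t_j+N,t_{j+1}-N]$, and $\alpha_0=f^m\alpha_r$. Thus
$f^m\alpha_r-\alpha_r=\sum_j(\alpha_{j-1}-\alpha_j)$. The loop
$f^{t_j}(\alpha_{j-1}-\alpha_j)$ converges uniformly to $C_{x_j}$, which gives
the formula.

If $r=1$ and $t_1=0$, then $\alpha_0$ and $\alpha_1$ are embedded straight arcs
crossing a bounded number of times. So the winding numbers of $\alpha_0-\alpha_1$
are bounded. Should $c$ or $d$ lie on $\alpha_1$, push the arc off it across a
small half-disc. This alters each of $\alpha_1$ and $f^m\alpha_1$ by the boundary
of a disc, and (c) follows.
\end{proof}

Let $o$ be non-singular. An \emph{$o$-polygon} is a disc $R$ bounded alternately
by segments of the stable and unstable leaves of $o$. These leaves are dense, so
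every point of $S$ has arbitrarily small neighbourhoods which are $o$-polygons.
If $x_1,\dots,x_{2k}$ are the successive corners of $R$, then, as $1$-chains,
\begin{equation}\label{polygon}
\partial R=\pm\sum_j(-1)^jC_{x_j}.
\end{equation}
In particular, for any distinct $c,d\notin W(o)$ there is a homoclinic point $x$
with $w(C_x;c,d)\ne0$.

\subsection{Splittings}

A system of numbers $[a,b;c,d]$ indexed by the points of a finite set
\emph{splits} if the set has a partition $A\sqcup B$, with $|A|,|B|\geqslant2$,
such that $[a,b;c,d]=0$ for all $a,b\in A$ and $c,d\in B$. This happens for the
linking numbers of $\Phi$ if $\Phi$ preserves a disc containing $A$ and no point
of $B$.

\begin{prop}\label{nonsplit}
If $m$ is a sufficiently large power of $p$, the linking numbers on $\Fix(f^m)$
do not split.
\end{prop}

\begin{proof}
Replacing $f$ by a power, assume that it has thirteen unmarked non-singular fixed
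points. Suppose that there are splittings $A\sqcup B$ for infinitely many $m$. We
may assume that $B$ contains two marked points $i$ and $j$.

First we show that the distance from $f^ta$ to $f^tb$ tends to zero, uniformly
in $a,b\in A$ and in $t$. If not, there are $a,b\in A$ and pairwise far times
$t_0,t_1,t_2$ such that the limits $a_k=\lim f^{t_k}a$ and $b_k=\lim f^{t_k}b$
satisfy $a_0\ne b_0$. Choose $o$ among the thirteen so that $W(o)$ misses all six
limits. Choose homoclinic points $x$ and $x'$ with
\[ w(C_x;a_0,b_0)\ne0,\qquad w(C_{x'};i,j)\ne0. \]
For $r=0,1,2$ let $d_r$ stay at $o$ with the excursion $x'$ at each of the times
$t_1,\dots,t_r$. Let $c_r$ have in addition the excursion $x$ at time $t_0$. The
function $[o,\,\cdot\,;i,j]$ is constant on $A$. By Lemma~\ref{excursion} it takes
three distinct values on the $c_r$, and three distinct values on the $d_r$. So
for some $r$ both $c_r$ and $d_r$ lie in $B$. But
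$[d_r,c_r;a,b]=w(C_x;a_0,b_0)\ne0$, a contradiction.

Now take distinct $a,b\in A$. For $t\in\Z/m$ let $\gamma_t$ be a shortest path
from $f^ta$ to $f^tb$. No non-constant geodesic is preserved by $f^m$, so
$f\gamma_t\ne\gamma_{t+1}$ for some $t$. These are two geodesics with the same
ends whose lengths tend to zero. The metric is non-positively curved away from
the one-pronged points, so both geodesics tend to a one-pronged point $o$.

Near $o$ the surface is $\R^2/{\pm1}$, and $f(X,Y)=(\lambda X,\lambda^{-1}Y)$.
Write $f^ta=\pm(X,Y)$ and $f^tb=\pm(X',Y')$. Neither point is $o$, since the
short geodesic would then be unique. As the points are periodic, no coordinate
vanishes. Which of the two short geodesics is shorter depends on the sign of
$XX'+YY'$, and the choice changes between $t$ and $t+1$. Hence $XX'$ and $YY'$
have opposite signs and comparable sizes. The two orbits remain close until they
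reach a fixed distance from $o$, both forwards and backwards, so $|X'/X|\to1$ and
$|Y'/Y|\to1$. Thus $f^ta$ and $f^tb$ lie in the two different sectors between the
stable and unstable prongs at $o$, in directions bounded away from the prongs.

Let $y$ stay at $o$ with one excursion at time $t$. Neither $o$ nor $y$ remains
close to $a$ at all times, so both lie in $B$. Consider the loop
$f^t(\alpha_0-\alpha_1)$ from the proof of Lemma~\ref{excursion}. In a fixed
neighbourhood of $o$ it consists of two radii whose directions tend to those of
the prongs. So $[o,y;a,b]=\pm1$, which is again a contradiction.
\end{proof}

\section{Recovering a map from linking numbers.}

The aim of this section is to show that a bijection of periodic points which
preserves most linking numbers comes from a homeomorphism.

\begin{theorem}\label{rigid}
Let $f$ and $g$ be pseudo-Anosov maps representing elements of $\Gamma(P)$.
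Suppose that for every large power $m$ of $p$ there is a bijection
$h_m\colon\Fix(f^m)\to\Fix(g^m)$ such that:
\begin{itemize}
\item[(i)] $h_mf=gh_m$, and $h_m$ fixes the marked points;
\item[(ii)] $h_m$ preserves $[a,b;c,d]$ whenever $a$ and $b$ are unmarked and
each of $c$ and $d$ is either marked or homologous to neither $a$ nor $b$.
\end{itemize}
Then for every large power $k$ of $p$ there is an orientation-preserving
homeomorphism $H$ with $Hf^k=g^kH$ which, for infinitely many $m$, agrees with
$h_m$ on $\Fix(f^k)$.
\end{theorem}

\begin{proof}
Rename $f^k$ and $g^k$ as $f$ and $g$, and write $h$ for $h_m$. The restriction
of $h$ to $\Fix(f)$ is eventually constant. If $k$ is large, (F3) provides a set
$O$ of nine pairwise non-homologous unmarked fixed points $o$ such that $o$ and
$ho$ are non-singular.

\emph{Step 1. If $y$ stays at $o\in O$ with one excursion, then $hy$ stays at
$ho$ with finitely many excursions.}

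Suppose that the orbit of $hy$ has an unbounded number of points outside the
chosen neighbourhood of $ho$. Then there is a point $x'\ne ho$, every
neighbourhood of which is visited an unbounded number of times. Choose
$z\in O-\{o\}$ with $x'\notin W(hz)$, and a homoclinic point $x$ of $hz$ with
$e=w(C_x;x',ho)\ne0$. Given $r$, take $r$ pairwise far times at which $hy$ visits
a small closed disc about $x'$ missing $C_x$. Let $hc$ stay at $hz$ with the
excursion $x$ at each of these times. Then $[hz,hc;hy,ho]=re$.

The homology classes of $c$ and $z$ differ by a bounded amount, and so do those
of $y$ and $o$. The difference between those of $z$ and $o$ grows linearly with
$m$. So (ii) applies, and $[o,y;c,z]=\pm re$. For large $r$ this contradicts
Lemma~\ref{excursion}(c).

The orbit of $hy$ therefore leaves the neighbourhood a bounded number of times.
Group these into classes of near times, and choose a time $t_j$ in each class.
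The orbit of $\lim g^{t_j}hy$ remains close to $ho$ in the distant past and
future, so this point is homoclinic. This proves the claim.

\emph{Step 2. Choosing an origin of time.}

Let $R$ be an $o$-polygon, with $o\in O$. Apply Step~1 to sequences whose single
excursions, at time $0$, are the corners of $R$. Then \eqref{polygon},
Lemma~\ref{excursion}(b) and (ii), with $d=\infty$, give
\begin{equation}\label{sum}
{\bf 1}_R(c)={\bf 1}_R(\infty)+\sum_j\psi_j(g^{t_j}hc).
\end{equation}
Here the $t_j$ are pairwise far, after near times have been merged, and
$\psi_j=w(C_j;\,\cdot\,,\infty)$ for a $1$-cycle $C_j$ in $W(ho)$. The formula
holds eventually for all $c$ such that $c$ and the $g^{t_j}hc$ keep a fixed
distance from the loops involved, apart from those in a bounded number of
homology classes.

Let $c$ be uniformly distributed in $\Fix(f^m)$, and pass to the limit of the
joint laws. By (F2) and (F3), formula \eqref{sum} holds almost surely and its
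summands are independent. The left-hand side takes exactly two values, while a
sum of two or more independent non-constant variables takes at least three. So
exactly one $\psi_j$ is non-constant, and the others vanish off their cycles.
Call the corresponding time $t(R)$.

Consider only polygons so small that any two are disjoint from a third. The
characteristic functions of disjoint polygons are not independent, so their
times are near. Hence all the $t(R)$ are near one time $t$. Replace $h$ by
$g^th$; this changes neither the hypotheses nor the restriction to $\Fix(f)$. Let
$\nu$ be the limit of the laws of $(c,hc)$ on $S\times S$. For each small
$o$-polygon $R$ we now have a function $\psi_R$, locally constant off a compact
subset of $W(ho)$, such that
\begin{equation}\label{graph}
{\bf 1}_R(x)=\psi_R(x')
\end{equation}
for $\nu$-almost all $(x,x')$. By \eqref{sum} the same equation holds at $(z,hz)$
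whenever $z\in\Fix(f)$ is marked or is not homologous to $o$.

The same argument applied to $h^{-1}$ produces a time $t'$. If $t'$ were far from
$0$, then for small polygons $R'$ of $g$ the event $x'\in R'$ would be
independent of $x$. But if $R'$ lies in an open set where $\psi_R=1$, this event
implies $x\in R$. So $t'$ is near $0$, and \eqref{graph} also holds with the
roles of $f$ and $g$ exchanged.

\emph{Step 3. The homeomorphism.}

Let $\Delta\subset S\times S$ consist of the support of $\nu$ and the points
$(z,hz)$ with $z\in\Fix(f)$. It is closed, it is invariant under $f\times g$, and
it projects onto both factors. Suppose that it contains $(x_1,x')$ and $(x_2,x')$
with $x_1\ne x_2$. Choose $o\in O$ such that $x_1,x_2\notin W(o)$,
$x'\notin W(ho)$, and neither $x_i$ is an unmarked fixed point homologous to $o$.
At most eight choices are excluded. Take a small $o$-polygon $R$ which contains
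$x_1$ and misses $x_2$. Both sides of \eqref{graph} are locally constant near the
two points of $\Delta$, so the equation holds at both. This gives
$1=\psi_R(x')=0$, which is absurd.

By symmetry, $\Delta$ is the graph of a homeomorphism $H$. It conjugates $f$ to
$g$ and agrees with $h$ on $\Fix(f)$. Some linking number $[o,o';i,j]$, with
$o,o'\in O$ and $i,j\in P$, is non-zero. It is preserved by $h$ and multiplied by
the degree of $H$, so $H$ preserves orientation.
\end{proof}

\section{Periodic orbits and $p$-groups.}

Here it is determined exactly which periodic points become identified in
$\hG=\hF\rtimes\Z_p$. This group is residually torsion-free nilpotent, so roots in
it are unique. Write $x\sim x'$ if $x,x'\in\hG$ are conjugate by an element of
$\hF$. The centraliser of a pseudo-Anosov element of $\Gamma(P)$ is torsion-free
and virtually cyclic, hence cyclic. Call the element \emph{primitive} if it
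generates its centraliser.

\begin{prop}\label{separate}
Let $f$ be primitive and let $z,z'\in\Fix(f^m)-P$. Then $\cl z\sim\cl{z'}$ if and
only if $z'=f^ez$ for some $e\in\Z\cap m\Z_p$. Moreover, $\cl z\not\sim x$ for
every peripheral $x\in G$.
\end{prop}

Recall that the \emph{Lefschetz class} of a self-map of a compact polyhedron is
the sum of its fixed point classes, weighted by index. Each is regarded as a
conjugacy class in the fundamental group of the mapping torus. The value of a
character on this sum is the alternating trace on chains with the corresponding
local coefficients \cite{Jiang}. We apply this to configuration spaces, as Jiang
and Zheng did in the study of forcing \cite{JZ}.

\begin{proof}[Proof of Proposition~\ref{separate}]
The element $\cl{f^ez}$ is conjugate to $\cl z$ by an element of degree $\pm e$.
If $e/m\in\Z_p$, that element can be multiplied by a $p$-adic power of $\cl z$ so
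as to lie in $\hF$. This proves sufficiency.

Now suppose that $\cl z\sim x$, where $x$ is $\cl{z'}$ or is peripheral. Let $k$
be a power of $p$ so large that the linking numbers on $\Fix(f^{mk})$ do not
split. Put $Z=\Fix(f^{mk})-P-\{z\}$, and let $\sigma$ be the permutation of $Z$
induced by $f^m$. Let $E$ be the mapping torus of $f^m$ acting on the space of
injections $Z\cup\{*\}\to S-P$. Evaluation at $*$ makes $E$ a bundle over a space
with fundamental group $G_m=F\rtimes\cl{\tau^m}$. Its fibre $X$ is the space of
injections of $Z$ into the complement of $P$ and of one further point. The group
$\cl\sigma$ acts freely on $E$ by relabelling; put $\Pi=\pi_1(E/\sigma)$. For
$y\in G_m$ of degree $m$, let $\mathcal L_\sigma(y)$ be the Lefschetz class of the
monodromy along $y$ followed by $\sigma^{-1}$. We regard it as an integral
combination of conjugacy classes of $\widehat\Pi$.

\emph{Step 1. $\mathcal L_\sigma(\cl z)=\mathcal L_\sigma(x)$.}

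It is enough to evaluate the character of a representation $V$ of a finite
$p$-quotient of $\Pi$. Take $V$ over the integers of a finite extension of
$\Q_p$. Monodromy gives a homomorphism from $G_m$ to the units of the finite ring
of homotopy classes of endomorphisms of $C_*(X;V/p^l)$, and it commutes with
$\sigma$. Over the residue field, $V$ is an iterated extension of trivial
representations. Also, $G_m$ acts trivially on the homology of $X$, whose
cohomology is torsion-free and generated by the winding numbers of cross-ratios.
So each $y-1$ is nilpotent over the residue field, and hence in the finite ring.
Thus $G_m$ acts through a finite $p$-group, in which $\cl z$ and $x$ are
conjugate. The two traces agree modulo $p^l$ for every $l$.

\emph{Step 2. Collisions contribute only split classes.}

The $k$th power of a fixed point class lies in $\pi_1E$. Call the winding numbers
of the cross-ratios along this loop its \emph{pattern}. Up to relabelling by
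powers of $\sigma$, the pattern depends only on the conjugacy class in
$\widehat\Pi$.

Represent the monodromy by a homeomorphism $\Phi$ of $S$ which is quasiconformal
for some complex structure, and join $\Phi$ to the identity through uniformly
quasiconformal maps. For $\cl z$ and $\cl{z'}$ take $\Phi=f^m$. For peripheral
$x$ take a map preserving a disc which contains $*$ and just one marked point.

Embed $X$ in a product of Riemann spheres by means of all the cross-ratios. Its
closure and its frontier are projective varieties. A fine triangulation gives a
deformation retraction $r$ of $X$ onto a compact polyhedron $X_\delta$, the
complement of a small regular neighbourhood of the frontier, whose tracks have
diameter less than $\delta$. We compute with $r\sigma^{-1}\Phi$ on $X_\delta$. A
fixed point is either \emph{genuine}, meaning that it is fixed by
$\sigma^{-1}\Phi$, or lies on the boundary of $X_\delta$. The pattern of a
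genuine fixed point consists of its linking numbers under $\Phi^k$.

For small $\delta$ the patterns of all the other fixed points split. Indeed, take
a sequence of such points with $\delta\to0$. Along a subsequence, the points with
labels in some set $A$ tend to a common limit, and the remaining points stay away
from it. Here $|A|\geqslant2$, and $A$ contains at most one marked point. For
$a,b\in A$ and $c,d\notin A$ the cross-ratio tends to $1$. The loop defining the
pattern is made of $k$ uniformly quasiconformal isotopies and $k$ tracks of the
retraction. Normalised uniformly quasiconformal maps are equicontinuous, so the
cross-ratio stays near $1$ along the whole loop. Its winding number is zero.

\emph{Step 3. A permutation of the periodic points.}

For $\cl z$, the genuine fixed points are the permutations of $Z$ commuting with
$\sigma$. They all have the same index, the product of the indices of the
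$f^m$-orbits in $Z$, and this is non-zero. The pattern of the identity
permutation does not split. So its class has a non-zero coefficient in
$\mathcal L_\sigma(\cl z)$. By Steps~1 and~2 it is also the class of a genuine
fixed point for $x$. If $x$ were peripheral, the pattern of this point would
split. Hence $x=\cl{z'}$.

The fixed point is then a permutation $h_k$ of $\Fix(f^{mk})$ which commutes with
$f^m$, fixes $P$ and sends $z$ to $z'$. The element of $\widehat\Pi$ conjugating
the two classes can be given degree zero, by multiplying it by a $p$-adic power
of one of them. After composing $h_k$ with a power of $f^m$, it can also be taken
in the closure of $\pi_1E$. Apply the cross-ratios and the coordinate projections
to the $k$th powers of the classes. This shows that $h_k$ preserves all linking
numbers, and that $\cl{h_kc}\sim\cl c$ for every unmarked $c$.

\emph{Step 4. Conclusion.}

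Apply Theorem~\ref{rigid} to $f^m$ and the permutations $h_k$. For each large
power $k_0$ of $p$ we get a homeomorphism $H$ which commutes with $f^{mk_0}$ and
agrees with some $h_k$ on $\Fix(f^{mk_0})$. As $f$ is primitive, $H$ is isotopic
to some $f^e$. By (F1) the two maps agree on periodic points. So $z'=f^ez$.
Taking roots, $\cl{f^ec}\sim\cl c$ for all $c\in\Fix(f^{mk_0})-P$.

Suppose that $e\notin m\Z_p$ for every $k_0$. Then these exponents have a
non-zero limit point $e_\infty\in\Z_p$. By (F3), each $\gamma\in F$ is a limit in
$\hG$ of elements $\cl c$ with $c\in\Fix(f^{mk_0})$ and $k_0\to\infty$. Hence
$\beta^{e_\infty}(\gamma)\sim\gamma$ for all $\gamma$. The exponents with this
property form a closed subgroup of $\Z_p$, which therefore contains a positive
integer. Elements of $F$ which are conjugate in $\hF$ are conjugate in $F$
\cite[Theorem 3.2]{Paris}. So a positive power of $\beta$ fixes every conjugacy
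class of $F$. This is impossible for a pseudo-Anosov braid.
\end{proof}

\section{Fox calculus and linking numbers.}

This section proves Theorem~\ref{main} for pure pseudo-Anosov braids. It is
convenient to treat all the marked points alike. Call two elements of $\Gamma(P)$
\emph{$p$-equivalent} if they are conjugate in the outer automorphism group of
$\widehat{\pi_1(S-P)}$, by an automorphism $\varphi$ which preserves the conjugacy
class of the loop around each marked point.

Such a pair lifts to braids with $\varphi\beta\varphi^{-1}=\beta'$, where
$\varphi$ is a pure Artin automorphism. Indeed, normalise $\varphi$ to fix
$\partial$ and take any lifts. Then $\varphi\beta\varphi^{-1}$ and $\beta'$
differ by conjugation by $\partial^a$, with $a\in\Z_p$. On the two-step nilpotent
quotient of $\hF$ the maps $\varphi$ and $\beta$ commute, so the linking numbers
of the strands of $\beta$ and $\beta'$ all differ by $\pm a$. Thus $a$ is an
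integer, and $\beta'$ can be corrected by full twists. It also follows that
$p$-equivalent elements have the same linking numbers on $P$.

\begin{theorem}\label{pA}
An element of $\Gamma(P)$ which is $p$-equivalent to a pseudo-Anosov element is
conjugate to it.
\end{theorem}

The proof occupies the rest of the section. Let $\beta$ be pseudo-Anosov, and
extend $\varphi$ to an isomorphism $\hG\to\hG'$ by $\tau\mapsto\tau'$. It induces
the identity on $H_1=\Z_p^{n+1}$.

\subsection{Matching the periodic points}

Put $A=\Z_p[[\hF]]$ and $\Lambda=\Z_p[[\hG]]$. The augmentation ideal $I$ of $A$
is free on the elements $e_j=x_j-1$, both as a left and as a right module. So
$J=I\Lambda$ is a two-sided ideal of $\Lambda$ which is free as a right module.
Traces of its endomorphisms are $\Z_p$-valued measures on the space of conjugacy
classes of $\hG$. The measure defined by $a\in\Lambda$ is written $|a|$.

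By the formula of Fadell and Husseini \cite{FH}, the Lefschetz class of $\beta$ is
$|\tau|-\tr(\tau)$, where $\tau$ acts on $J$ by left multiplication. It is
therefore preserved by $\varphi$. In degree one, conjugacy in $\hG$ is the
relation $\sim$. Applying this to powers, we see that $\varphi$ takes the
Lefschetz class of $\beta^m$ to that of $\beta'^m$, both being read modulo $\sim$.

Write $f=f_0^l$ with $f_0$ primitive and $l>0$. By Proposition~\ref{separate},
unmarked points with equivalent classes lie in one $f_0$-orbit, so they have the
same index. They are not equivalent to boundary classes, and all boundary classes
have negative index. Hence nothing cancels: every periodic element of degree $m$
occurs in the Lefschetz class of $\beta^m$.

It follows that $\beta'$ is pseudo-Anosov. Otherwise it has a representative
preserving a disc which contains, say, $1$ and $2$ but neither $3$ nor $\infty$.
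An orbit outside the disc links the first two strands equally. An orbit inside
links the third strand at the same rate as the first strand does. So the homology
classes of all orbits lie in two hyperplanes, and this contradicts (F4) for $G$.

Let $g=g_0^{l'}$ represent $\beta'$, with $g_0$ primitive and $l'>0$. We now know
that $\varphi$ gives a bijection between the periodic elements of $G$ and $G'$
modulo $\sim$. It also matches the peripheral elements. For the centraliser of
$x_i$, or of $\partial$, in $\hG$ is the closure of a peripheral subgroup, and
the elements of that subgroup are those whose homology class is integral.

Let $r$ and $r'$ be the parts of $l$ and $l'$ prime to $p$, and let $m$ be a power
of $p$. By Proposition~\ref{separate}, the coefficient of an unmarked
non-singular point in the Lefschetz class of $\beta^m$ divides $r$. It is $\pm r$
if the point has $f_0$-period $lm$. The number of classes of such points tends to
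infinity with $m$, while the number of singular and boundary classes is bounded.
So $r=r'$. The outer automorphisms of $\hF$ acting trivially on homology form a
pro-$p$ group, in which $r$th roots are unique. Hence $f_0^{l/r}$ and
$g_0^{l'/r}$ are $p$-equivalent, and we may assume that $r=1$.

Now, for $m$ a power of $p$, distinct points of $\Fix(f^m)-P$ are inequivalent,
and likewise for $g$. The rule $\varphi\cl c\sim\cl{h_mc}$, together with the
identity on $P$, defines a bijection $h_m\colon\Fix(f^m)\to\Fix(g^m)$. It
satisfies $h_mf=gh_m$, and it preserves the indices and homology classes of
unmarked points.

\begin{prop}\label{linking}
Let $a,b,z\in\Fix(f^m)-P$, with $z$ homologous to neither $a$ nor $b$. Then $h_m$
preserves $[a,b;z,\infty]$.
\end{prop}

The numbers $[a,b;i,\infty]$ with $i\in P$ depend only on homology classes. So, by
additivity, this proposition gives condition (ii) of Theorem~\ref{rigid}. Then
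$f^k$ and $g^k$ are conjugate in $\Gamma(P)$ for some $k$, and Theorem~\ref{pA}
follows by uniqueness of roots.

\subsection{Proof of Proposition~\ref{linking}}

Replacing $\beta$ and $\beta'$ by their $m$th powers, assume that $m=1$, and write
$h=h_1$. The idea is to remove the point $z$ from the surface and to take the
Lefschetz class of what remains. The representation which arises is a form of the
Long--Moody construction \cite{Long}, or of middle convolution \cite{DR}. Its
first-order terms are versions of Turaev's intersection and self-intersection
forms \cite{Turaev,MT}.

Remove from $S-P$ a small disc near $\infty$. The fundamental group, based on the
new boundary, is $F^+=F*\cl y$. Here $y$ is the boundary loop and $y\partial$
goes around $\infty$. Put $x_k'=y^{-1}x_ky$, and define $\alpha_k$ by
\[ y\mapsto y,\qquad x_j\mapsto x_kx_jx_k^{-1}\ \ (j<k),\qquad x_k\mapsto x_k',
\qquad x_j\mapsto x_k'x_jx_k'^{-1}\ \ (j>k). \]
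This conjugates $y\partial$ by $x_k$. So, by Artin's characterisation of braids,
it is a pure mapping class of the new surface. Modulo $y$ it is conjugation by
$x_k$. Let $\beta$ act on $F^+$ fixing $y$.

The assignment $x_k\mapsto\alpha_k$, $\tau\mapsto\beta$ defines an action
$x\mapsto\alpha_x$ of $G$ on $F^+$. Indeed, the relations of $G$ hold up to twists
about the new boundary. Such twists are detected by the abelianisation of the
mapping class group, in which the relations hold because $\beta$ is pure.

Map $F^+\rtimes G$ to $G\times\cl s$ by $x_j\mapsto x_j$, $y\mapsto s$ and the
identity on $G$. Let $d\colon F^+\to J[s^{\pm1}]$ be the Fox derivation
\[ d(vv')=d(v)v'+d(v'),\qquad dx_j=e_j,\qquad dy=0. \]
By the chain rule, $R(x)e_j=d(\alpha_xx_j)\,x$ defines a representation of $G$ on
the free right module $J[s^{\pm1}]$. In the Fadell--Husseini formula for
$\alpha_x$ the terms of the base point and of $y$ cancel. So the image of its
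Lefschetz class is
\[ \mathcal L^+(x)=-\tr R(x). \]

For $z\in\Fix(f^t)-P$, the map $\alpha_{\cl z}$ is represented by $f^t$ with $z$
blown up as well. Hence
\begin{equation}\label{drilled}
\mathcal L^+(\cl z)=\sum_{c\ne z}\ind(c)\,s^{\ell(c,z)}\,|\cl c|+\cdots,
\end{equation}
where $c$ runs over unmarked fixed points. The omitted terms belong to $\cl z$
itself and to peripheral periodic elements. The exponent of $s$ along a loop is
its winding number about $z$ and $\infty$. So
\begin{equation}\label{exponent}
\ell(a,z)-\ell(b,z)=\pm[a,b;z,\infty],
\end{equation}
with a universal sign.

Next let $x$ be the class of a fixed point of $f^t$ on a boundary circle. Then
$\alpha_x$ is represented by attaching a pair of pants to that circle and letting
$f^t$ decay to the identity along a collar. All the new fixed points have class
$x$. Thus for \emph{every} periodic $x$, only periodic elements occur in
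$\mathcal L^+(x)$. In the same way only inverses of periodic elements occur in
$\mathcal L^+(x^{-1})$.

Now put $s=1+\eps$, with $\eps^2=0$. The matrices of $R$ are congruent to the
identity modulo the maximal ideal, so $R$ extends continuously to $\hG$. Direct
calculation gives
\[ R(\tau)v=\tau v,\qquad R(x_k)v=x_kv+\eps\,\eta(e_k,v)\qquad(v\in I). \]
Here $\eta\colon I\times I\to I$ is left $A$-linear in the first variable, right
$A$-linear in the second, and
\[ \eta(e_k,e_j)=0\ \ (j<k),\qquad \eta(e_k,e_k)=x_ke_k,\qquad
\eta(e_k,e_j)=e_ke_j\ \ (j>k). \]
Let $R'$ be the corresponding representation of $\hG'$.

\begin{lemma}\label{crossed}
There is a continuous map $u\colon\hG\to I$, with $u(xx')=u(x)+xu(x')x^{-1}$,
such that $\varphi^{-1}R'(\varphi x)\varphi-R(x)$ is left multiplication by
$\eps\,u(x)x$.
\end{lemma}

\begin{proof}
We first check that $\varphi$ preserves $\eta$. From
$\partial-1=\sum_je_jx_{j-1}\cdots x_1$ one finds that
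\[ \eta(a,\partial-1)=a\partial,\qquad \eta(a,e_j)\in Ae_j. \]
These two properties determine $\eta$, because the elements $e_jx_{j-1}\cdots x_1$
form a left basis of $I$. The first is preserved by $\varphi$. So is the second,
since for $\gamma\in\hF$
\[ \eta(a,\gamma^{-1}e_j\gamma)=\eta(a,\gamma^{-1}-1)e_j\gamma+\eta(a,e_j)\gamma
\in A\gamma^{-1}e_j\gamma. \]

Next, for $\gamma\in\hF$ and $v\in I$,
\[ R(\gamma)v=\gamma v+\eps\bigl(\eta(\gamma-1,v)+\mu(\gamma)v\bigr) \]
for some $\mu(\gamma)\in I$. This holds for the generators with $\mu=0$. It passes
to products with
$\mu(\gamma\gamma')=\mu(\gamma)\gamma'+\gamma\mu(\gamma')+\eta(\gamma-1,\gamma'-1)$,
and positive words are dense in $\hF$.

So on $\hF$ the difference of the two representations is left multiplication by
$\eps(\varphi^{-1}\mu(\varphi\gamma)-\mu(\gamma))$. On $\tau$ it is zero. The
difference is a cocycle, and the lemma follows.
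\end{proof}

Left multiplication by $a\in J$ maps $\Lambda$ into $J$, so its trace on $J$
equals its trace $|a|$ on $\Lambda$. Therefore
\begin{equation}\label{compare}
\mathcal L^+(x)-\varphi^{-1}\mathcal L'^+(\varphi x)=\eps\,|u(x)x|.
\end{equation}
Since $\varphi$ matches periodic elements, $u$ satisfies the hypothesis of the
next lemma.

\begin{lemma}\label{support}
Let $u\colon\hG\to A$ be continuous, with $u(xx')=u(x)+xu(x')x^{-1}$. Suppose that
for each periodic $x$ the measure $|u(x)x|$ is a finite combination of periodic
classes, and $|u(x^{-1})x^{-1}|$ is a finite combination of their inverses. Then,
for every $x\in G$, the measure $|u(x)x|$ is supported on classes with the same
image as $x$ in $H_1(\hG)$.
\end{lemma}

This is proved below. Take $x=\cl z$ in \eqref{compare}, and look at the
coefficient of $\eps|\cl a|$. On the right it is zero, by Lemma~\ref{support}. On
the left it is $\ind(a)\bigl(\ell(a,z)-\ell'(ha,hz)\bigr)$, by \eqref{drilled} and
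Proposition~\ref{separate}. So $\ell(a,z)=\ell'(ha,hz)$, and similarly for $b$.
Proposition~\ref{linking} now follows from \eqref{exponent}.

\subsection{Proof of Lemma~\ref{support}}

Let $Q=G/K$ be a finite $p$-group, and let $q\in Q$. Let $G_q$ be the preimage of
$\cl q$, and let $H$ be $H_1(G_q)$ modulo torsion. Write $t^v$ for $v\in H$
regarded as an element of the group ring. Define a continuous linear map
${\rm pr}\colon A\to\Z_p[[\widehat H]]$ by sending $\gamma\in F$ to $t^{[\gamma]}$
if $\gamma$ lies over $q$, and to $0$ otherwise. It is invariant under conjugation
by $G_q$. So ${\rm pr}\circ u$ induces a homomorphism
\[ \omega\colon H\to\Z_p[[\widehat H]]. \]
We claim that $\omega$ takes values in $\Z_p$.

For $x\in K$ and $k\in Q$, let $k\cdot x\in H$ be the class of the conjugate of
$x$ by a lift of $k$. Consider the class function which sends an element of $\hG$
to the sum of the monomials of those of its $Q$-conjugates which lie over $q$. Its
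value on $|u(x)x|$ is
\begin{equation}\label{theta}
\Theta(x)=\sum_{k\in Q}\omega(k\cdot x)\,t^{k\cdot x}.
\end{equation}
Indeed, if $x'=kxk^{-1}$ with $k\in G$, then
$ku(x)k^{-1}=u(x')+x'u(k)x'^{-1}-u(k)$, and ${\rm pr}$ kills the sum of the last
two terms. Let $\mathcal C\subset H\otimes\R$ be the cone spanned by the periodic
elements of $G_q$. By hypothesis, if $x\in K$ is periodic then $\Theta(x)$ and
$\Theta(x^{-1})$ are Laurent polynomials, supported in $\mathcal C$ and in
$-\mathcal C$ respectively.

\emph{The values of $\omega$ are Laurent polynomials.} Apply \eqref{theta} to the
powers of a periodic $x$, collect the terms with equal $k\cdot x$, and invert a
Vandermonde matrix. This shows that $\omega(x)$ is a rational function on the
torus $T={\rm Hom}(H,\overline\Q_p^{\times})$. By (F4) all values of $\omega$ are
rational. They are also given by power series with integral coefficients, so they
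have no poles at points of $p$-power order.

Suppose that some value has a pole along a prime divisor $D$. Let $\chi$ be a
general point of $D$. Taking the coefficient at $\chi$ of the highest order of pole
which occurs gives a non-zero homomorphism $\rho\colon H\to\overline\Q_p$. Then
\[ \sum_{k\in Q}\rho(k\cdot x)\,\chi(k\cdot x)=0 \]
for all periodic $x\in K$. An exponential polynomial which vanishes on a
generating semigroup vanishes identically, so by (F4) this holds on $H_1(K)$.

The group $Q$ acts on the torus $T_K$ of characters of $H_1(K)$ modulo torsion.
Restriction maps $T$ onto the identity component of $T_K^{\cl q}$, and its kernel
is a finite $p$-group. Let $\Sigma\supseteq\cl q$ be the stabiliser of $\chi|_K$.
Since $\chi$ is general, $\Sigma$ fixes the whole image of $D$. By linear
independence of characters,
\[ \sum_{k\in\Sigma}\rho(k\cdot x)=0\qquad(x\in K). \]
If $\dim T_K^\Sigma=\dim T$, then $\Sigma$ fixes $\rho|_K$, and this equation says
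that $\rho=0$. So $\dim T_K^\Sigma=\dim D$, and the image of $D$ is a component of
$T_K^\Sigma$. The group of components of $T_K^\Sigma$ is killed by $|\Sigma|$.
Hence the image of $D$, and therefore $D$ itself, contains a point of $p$-power
order. This is a contradiction.

\emph{The values of $\omega$ are constants.} By (F4), each extreme ray of
$\mathcal C$ contains the class $\xi$ of a periodic element $x\in K$, and these
classes span $H\otimes\R$. Let $t^v$ occur in $\omega(\xi)$. For large $N$, the
terms of $\Theta(x^{\pm N})$ with different $k\cdot x$ have disjoint supports. So
$N\xi+v\in\mathcal C$ and $-N\xi+v\in-\mathcal C$. As the ray is extreme, $v$ is a
multiple of $\xi$. But $v$ has degree zero, so $v=0$. This proves the claim.

The claim holds for every $q$. So for $x\in K$, the image of $u(x)$ in the
measures on $Q\times H_1(\hG)$ is supported on $Q\times\{0\}$. For arbitrary
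$x\in G$, choose $N>0$ with $x^N\in K$. Then $u(x^N)=\sum_{0\leqslant
j<N}x^ju(x)x^{-j}$, whence $|u(x^N)x|=N|u(x)x|$. So the image of $|u(x)x|$ in the
conjugacy classes of $Q\times H_1(\hG)$ is supported over the homology class of
$x$. Since $Q$ is arbitrary, the lemma follows. \qed

\section{Reducible braids.}

It remains to remove the pseudo-Anosov hypothesis. This is done by forgetting
strands. For $T\subset P$ let $\beta_T\in\Gamma(T)$ be the image of
$\beta\in\Gamma(P)$. If $\beta$ and $\beta'$ are $p$-equivalent, so are $\beta_T$
and $\beta'_T$.

\begin{lemma}\label{curve}
Let $P=A\sqcup B$ with $|A|,|B|\geqslant2$. Then $\beta$ preserves a curve
separating $A$ from $B$ if and only if
\begin{itemize}
\item[(a)] $[a,b;c,d]=0$ for all $a,b\in A$ and $c,d\in B$, and
\item[(b)] $\beta_T$ is not pseudo-Anosov for any $T$ with
$|T\cap A|,|T\cap B|\geqslant2$.
\end{itemize}
\end{lemma}

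\begin{proof}
The conditions are clearly necessary. For the converse, cut along the canonical
reduction system. Since $\beta$ is pure, it preserves each piece and acts on it as
the identity or as a pseudo-Anosov map. Between two identity pieces it twists
non-trivially. The holes and punctures of a piece partition $P$ into at least
three \emph{branches}, and into at least four if the piece is pseudo-Anosov.

If $A$ and $B$ each meet at least two branches of a piece, then it is an identity
piece. For otherwise one could choose a point from each branch, including two from
$A$ and two from $B$, and this would violate (b).

Suppose that some reducing curve has points of both $A$ and $B$ on each side. Then
both adjacent pieces are identity pieces. On one side choose $a\in A$ and $c\in B$
in different branches of the adjacent piece. Choose $b\in A$ and $d\in B$ similarly
on the other side. Then $\beta_{\{a,b,c,d\}}$ is a non-trivial power of the twist
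about the curve, and this violates (a).

So each reducing curve has a side whose marked points all lie in $A$ or all lie in
$B$. Direct the corresponding edge of the dual tree away from such a side, and take
a sink. Each branch of this piece lies in $A$ or in $B$. If $A$ or $B$ is a single
branch, it is cut off by a reducing curve. If not, the piece is an identity piece,
and it contains a suitable curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We show by induction on $|P|$ that $p$-equivalent elements
$\beta,\beta'\in\Gamma(P)$ are conjugate. The group is trivial for
$|P|\leqslant3$. By Theorem~\ref{pA} we may assume that $\beta$ preserves an
essential curve $C$, which divides $P$ into $A$ and $B$. Condition (a) of
Lemma~\ref{curve} is invariant under $p$-equivalence. By Theorem~\ref{pA} so is
(b). Thus $\beta'$ preserves a curve giving the same partition, and after a
conjugation in $\Gamma(P)$ it preserves $C$.

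Choose $a\in A$ and $b\in B$. Forgetting points maps the stabiliser of $C$ onto
$\Gamma(A\cup\{b\})\times\Gamma(B\cup\{a\})$, and the kernel is generated by the
twist about $C$. By induction, after a further conjugation $\beta$ and $\beta'$
differ by a power of this twist. They have the same linking numbers, so they are
equal.

Now let $\beta$, $\beta'$ and $\varphi$ be as in the theorem. Conjugating $\beta'$
by a braid, assume that $\varphi$ is pure. Put $N=n!$. The pure braids $\beta^N$
and $\beta'^N$ have $p$-equivalent images in $\Gamma(P)$, so they are conjugate up
to a power of the full twist. They act in the same way on the two-step nilpotent
quotient of $\hF$, so their strands have the same linking numbers and this power is
trivial. By \cite{GM}, $\beta$ and $\beta'$ are conjugate.
\end{proof}

\section{Final Remarks.}

The separation problem for knots is not settled by these results. The reason is
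given below, together with two limitations of Theorem~\ref{links}.

\subsection{The role of the axis}
The invariants used here depend only on nilpotent quotients of the link group. For
a knot these quotients are cyclic. Adding an axis makes the group residually a
$p$-group, and Theorem~\ref{main} says that its pro-$p$ completion then remembers
the whole closed braid. For the same reason the comparison is only among links of
the form $L(\beta)$: tying a local knot in a strand does not change these
invariants. They are unchanged by concordance, so the hypothesis on invariants in
Theorem~\ref{links} may be replaced by concordance of $L(\beta)$ and $L(\beta')$
in $S^3$.

\subsection{Coefficients and permutations}
Finite coefficients are needed in Section~1 to make every function of the Milnor
invariants a polynomial. The argument does not show that rational finite type
invariants separate the links $L(\beta)$. Nor does it cover permutations whose
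order has two prime factors. For those, one would have to pass to a cyclic cover
which is invisible in the pro-$p$ completion. A concordance in the solid torus
lifts to that cover, which is why Theorem~\ref{concordance} needs no such
restriction.

\end{document}
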